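\documentclass{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\newcommand{\Cb}{{\mathbb C}}
\newcommand{\Nb}{{\mathbb N}}
\newcommand{\Rb}{{\mathbb R}}
\newcommand{\Ec}{{\mathcal E}}
\newcommand{\Hc}{{\mathcal H}}
\newcommand{\Kc}{{\mathcal K}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[A sharp Lyapunov type theorem]
      {A Lyapunov type theorem with the optimal leading constant}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $u_1, \ldots, u_m \in \Cb^d$ satisfy $\sum u_iu_i^* \leq I$ and
$\|u_i\|^2 \leq \epsilon$. Akemann and Weaver proved that every
combination of the matrices $u_iu_i^*$ with coefficients in $[0,1]$ lies
within $O(\epsilon^{1/8})$ of a sum $\sum_{i \in S} u_iu_i^*$. The correct
order is now known to be $\epsilon^{1/2}$. We determine the leading
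constant: the worst case error lies between $\sqrt{\epsilon(1-\epsilon)}$
and $\sqrt{\epsilon} + O(\epsilon\log(1/\epsilon))$. The upper bound holds
for positive matrices of any rank with trace at most $\epsilon$. The same
method gives every graph of maximum degree $k$ a signing of norm at most
$2\sqrt{k} + O(k^{1/3})$, an asymptotic form of the Bilu-Linial conjecture.
\end{abstract}

\maketitle

Akemann and Weaver \cite{AW} deduced the following approximate Lyapunov
theorem from the solution of the Kadison-Singer problem by Marcus,
Spielman, and Srivastava \cite{MSS}:
\begin{theo}\label{awthm}
Suppose $u_1, \ldots, u_m \in \Cb^d$ satisfy $\sum_i u_iu_i^* \leq I$ and
$\|u_i\|^2 \leq \epsilon$, and let $t_1, \ldots, t_m \in [0,1]$. Then for
some $S \subseteq \{1, \ldots, m\}$,
$$\left\|\sum_{i \in S} u_iu_i^* - \sum_{i=1}^m t_iu_iu_i^*\right\|
= O(\epsilon^{1/8}).$$
\end{theo}
\noindent Matrices carry the operator norm and the semidefinite order.
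Write $\Delta(\epsilon)$ for the least bound that can be put on the right
side, uniformly in $d$, $m$, the $u_i$, and the $t_i$. Thus
$\Delta(\epsilon)$ measures how far the image of the cube $[0,1]^m$ under
$t \mapsto \sum t_iu_iu_i^*$ can be from the image of its vertices.

An easy example shows that $\Delta(\epsilon)$ is at least of order
$\sqrt{\epsilon}$. Take the vectors $(e_a - e_b)/\sqrt{d}$ for
$1 \leq a < b \leq d$, so that $\epsilon = 2/d$, and let all the
coefficients be $\frac{1}{2}$. Whichever set $S$ is chosen, every
off-diagonal entry of the error matrix is $\pm\frac{1}{2d}$. Its norm is
therefore at least $\sqrt{d-1}/(2d)$, which is about $\sqrt{\epsilon/8}$.

This order is correct. Kyng, Luh, and Song \cite{KLS} proved
$\Delta(\epsilon) \leq 2\sqrt{\epsilon}$, and Xie, Xu, and Zhu \cite{XXZ}
lowered the bound to $\frac{3}{2}\sqrt{\epsilon}$. For Weaver's problem,
in which $\sum u_iu_i^* = I$ and every $t_i$ is $\frac{1}{2}$, Song and Yue
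\cite{SY} have announced that the best constant in front of
$\sqrt{\epsilon}$ lies between $1$ and $1.088$. (We quote this from
\cite{V}, where it is stated for signed sums, with both numbers doubled.)
Bownik \cite{Bo} obtained $O(\sqrt{\epsilon})$ for positive matrices of any
rank with trace at most $\epsilon$, and in that setting Jadbabaie, Saberi,
and Sra \cite{JSS} achieve $1.69\sqrt{\epsilon}$ in polynomial time.

We will show that for $0 < \epsilon \leq \frac{1}{2}$,
$$\sqrt{\epsilon(1-\epsilon)} \leq \Delta(\epsilon) \leq
\sqrt{\epsilon} + O(\epsilon\log(1/\epsilon)).$$
Hence $\Delta(\epsilon)/\sqrt{\epsilon} \to 1$ as $\epsilon \to 0$. The upper
bound is the main result. It holds in any rank, and it has a version that
is sensitive to the variances $t_i(1-t_i)$ (Theorem \ref{main}). In
Section 2 we adapt the proof to Hermitian matrices of bounded rank and
apply it to graph signings. Section 3 treats infinite dimensions. The
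lower bound, a standard random matrix argument, is in Section 4.

(One would like to know whether $\Delta(\epsilon) \leq \sqrt{\epsilon}$
for every $\epsilon$, with no error term. We have not been able to decide
this. The absolute constant in our error term is very large, so the bounds
quoted above remain numerically better unless $\epsilon$ is very small.)

The proof minimizes a spectral potential over the cube and shows that a
minimizer can be found at a vertex. Potentials of this kind were introduced
for the Kadison-Singer problem by Ezeunala and Jiang \cite{EJ}, Kathuria
\cite{Ka}, and Song and Yue \cite{SY}; they are modeled on Lehner's formula
for the norm of a free semicircular sum \cite{L}. The trace penalty, the
second variation, and the test that rounds a heavy coordinate are all found
in \cite{EJ}. The treatment of higher rank by traces, and the ideas of
completing a square and orthonormalizing the first order responses, are
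found in \cite{JSS}. Those papers inflate the variance in the potential by
a constant factor. We keep the true variance to leading order. What makes
this possible is that the interaction between coordinates, which need not
be small in operator norm, is small in trace norm compared with the number
of fractional coordinates, provided the norm is computed in the right inner
product.

\section{The main result}

We need three lemmas. The first describes a local minimum of the potential,
the second extracts from this an inequality at a single index, and the third
provides a weight function that violates the inequality.

To control both ends of the spectrum at once we work in the real vector
space $\Hc$ of Hermitian elements of $M_d(\Cb) \oplus M_d(\Cb)$. A linear
map $T: \Hc \to \Hc$ is {\it positive} if it preserves positive
semidefiniteness, and {\it symmetric} if $\tr T(X)Y = \tr XT(Y)$. Each
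positive definite $R \in \Hc$ defines a euclidean norm
$\|X\|_R = (\tr RX^2)^{1/2}$, and $\|T\|_{1,R}$ denotes the trace norm of
$T$ as an operator on this euclidean space. We will often use the facts that
$b^2 \leq (\tr b)b$ and $(\tr bX)^2 \leq (\tr b)(\tr bX^2)$ when $b \geq 0$.

\begin{lemma}\label{lem1}
Let $J$ be a finite nonempty set, let $\delta > 0$, and let $W$ and $H_i$
$(i \in J)$ belong to $\Hc$. Suppose that
$$\lambda_{\max}\left(G^{-1} + W + \sum_{i \in J}
\big(x_iH_i + N_i(x_i, G)\big)\right) + \delta\tr G$$
has a local minimum at $(x,G) \in \Rb^J \times \Hc$, where $G$ is positive
definite and the $\Hc$-valued functions $N_i$ are smooth near this point.
Write the Taylor expansion
$$G^{1/2}N_i\big(x_i + \xi_i, G^{1/2}(I+X)G^{1/2}\big)G^{1/2}
= n_i + \xi_i n_i' + T_i(X) + \omega_i(\xi_i, X) + \cdots$$
with $T_i$ linear and $\omega_i$ quadratic, and put $T = \sum T_i$ and
$z_i = G^{1/2}H_iG^{1/2} + n_i'$. If every $T_i$ is positive and symmetric,
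then $1 - T$ is invertible and there is a positive definite $R \in \Hc$ such
that
\begin{enumerate}
\item[(a)] $T(R) \leq R$;
\item[(b)] $\tr Rz_i = 0$ for all $i \in J$;
\item[(c)] $\|X\|_R^2 + \sum \tr R\,\omega_i(\xi_i, X) \geq 0$ whenever
$(1-T)X = \sum \xi_iz_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Psi(x,G)$ be the argument of $\lambda_{\max}$. When $G$ is replaced by
$G^{1/2}(I+sX)G^{1/2}$, the derivative of $\Psi$ at $s = 0$ is
$G^{-1/2}(T(X) - X)G^{-1/2}$. The right derivative of the function being
minimized is therefore
$$\max_R\, \tr\big((T(R) - R + \delta G)X\big),$$
where $R$ runs over the matrices $G^{-1/2}\Omega G^{-1/2}$ with
$\Omega \in \Hc$ a density matrix supported on the top eigenspace of
$\Psi(x,G)$. This is nonnegative for every $X$, so the compact convex set of
matrices $T(R) - R + \delta G$ cannot be separated from $0$. Thus some
$R \geq 0$ satisfies
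$$R - T(R) = \delta G.$$
This $R$ is positive definite, and $T(R) \leq cR$ for some $c < 1$. Every
element of $\Hc$ lies between two multiples of $R$, so the positivity of $T$
gives $T^k \to 0$. Hence $1 - T$ is invertible.

Fix $\xi \in \Rb^J$. By the implicit function theorem there is a smooth curve
$X(s) = sX + O(s^2)$ along which
$\Psi(x + s\xi, G^{1/2}(I + X(s))G^{1/2})$ is constant. Expanding this
identity gives
$$(1-T)X(s) = s\sum \xi_iz_i
+ s^2\left(X^2 + \sum \omega_i(\xi_i, X)\right) + O(s^3).$$
In particular $(1-T)X = \sum \xi_iz_i$. Since $\lambda_{\max}$ does not
change along the curve, $\delta\tr GX(s) = \tr R(1-T)X(s)$ has a local
minimum at $s = 0$. Its first and second derivatives yield (b) and (c).
\end{proof}

If $T$ were zero, we could take $X = z_i$ in (c) and get an inequality
involving only the index $i$. The next lemma says that this is still
possible for some $i$, at a price proportional to $\|T_i\|_{1,R}$. No bound
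on $(1-T)^{-1}$ is needed.

\begin{lemma}\label{lem2}
Let $J$ be a finite nonempty set, let $R \in \Hc$ be positive definite, and
let $T_i$ $(i \in J)$ be positive maps with $T_i(R) \neq 0$. Assume that
$T = \sum T_i$ satisfies $T(R) \leq R$ and that $1 - T$ is invertible. Put
$\tau_i = \tr T_i(R)$ and $\ell_i(X) = \tr T_i(R)X$. Suppose $z_i \in \Hc$,
$\gamma_i > 0$, $p_i \in \Rb$, and $\theta_i \in [0,1]$ are such that
\begin{equation}\label{hyp}
\|X\|_R^2 + \sum_{i \in J}\left(\theta_i\frac{\ell_i(X)^2}{\tau_i}
+ p_i\xi_i\ell_i(X) - \gamma_i\xi_i^2\right) \geq 0
\end{equation}
whenever $(1-T)X = \sum \xi_iz_i$. Then for some $i \in J$,
\begin{equation}\label{local}
\gamma_i \leq (1 + \theta_i)\|z_i\|_R^2 + p_i\ell_i(z_i)
+ 12\|T_i\|_{1,R}(\gamma_i + p_i^2\tau_i).
\end{equation}
\end{lemma}

\begin{proof}
Give $\Hc$ the norm $\|\cdot\|_R$. We have
$\ell_i(X)^2/\tau_i \leq \tr T_i(R)X^2$, and the sum of these terms is at
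most $\|X\|_R^2$. So there is a linear map $D: \Hc \to \Hc$ with
$\|DX\|_R^2 = \|X\|_R^2 - \sum \ell_i(X)^2/\tau_i$. Put
$$\lambda_i = \frac{p_i\sqrt{\tau_i}}{2} \qquad\mbox{and}\qquad
\Lambda_i = \gamma_i + \frac{\lambda_i^2}{1 + \theta_i}.$$
Let $\Ec$ be $\Rb^J$ with the norm $(\sum \Lambda_i\xi_i^2)^{1/2}$, and let
$\Kc = \Rb^J \oplus \Hc$, with the standard norm on the first summand. Define
$\iota: \Hc \to \Kc$, $L: \Ec \to \Kc$, and $M: \Ec \to \Hc$ by
$$\iota X = \left(\sqrt{\frac{1+\theta_i}{\tau_i}}\,\ell_i(X)\right)_{i}
\oplus DX, \qquad
L\xi = \left(\frac{\lambda_i\xi_i}{\sqrt{1+\theta_i}}\right)_{i} \oplus 0,
\qquad M\xi = \sum \xi_iz_i.$$
Then $L$ is a contraction and
$\|X\|_R \leq \|\iota X\| \leq \sqrt{2}\|X\|_R$. In particular $\iota$ has a
contractive left inverse $\iota^+$, and $\tilde{T} = \iota T\iota^+$ has
trace norm at most $\sqrt{2}\sum \|T_i\|_{1,R}$.

The left side of (\ref{hyp}) equals
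$\|\iota X + L\xi\|^2 - \|\xi\|_\Ec^2$. So the hypothesis says that
$Y = \iota(1-T)^{-1}M + L$ does not decrease norms. Its polar decomposition
is therefore $Y = VP$ with $V$ an isometry and $P \geq 1$. Now let
$Z = \iota M + L$. Then
$$Z = Y - \tilde{T}(Y - L) = (V - E)P, \qquad\mbox{where}\qquad
E = \tilde{T}(V - LP^{-1}),$$
and the trace norm of $E$ satisfies
$\|E\|_1 \leq 2\sqrt{2}\sum \|T_i\|_{1,R}$.

Let $\Theta$ be the operator on $\Kc$ which multiplies the $i$th coordinate
of $\Rb^J$ by $\theta_i/(1+\theta_i)$ and vanishes on $\Hc$. Since
$P^2 \geq 1$ and $0 \leq \Theta \leq 1$,
\begin{align*}
\tr (1-\Theta)ZZ^* &\geq \tr (1-\Theta)(V-E)(V-E)^*
\geq |J| - \tr\Theta - 2\|E\|_1\\
&\geq \sum_{i \in J}\left(\frac{1}{1+\theta_i}
- 4\sqrt{2}\|T_i\|_{1,R}\right).
\end{align*}
On the other hand, using the orthonormal basis $(\Lambda_i^{-1/2}e_i)$ of
$\Ec$ we find
$$\tr Z^*(1-\Theta)Z = \sum_{i \in J}\frac{1}{\Lambda_i}\left(\|z_i\|_R^2
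+ \frac{p_i\ell_i(z_i)}{1+\theta_i}
+ \frac{\lambda_i^2}{(1+\theta_i)^2}\right).$$
For some $i$, the $i$th term of this sum is at least the $i$th term of the
previous one. Multiplying that inequality by $(1+\theta_i)\Lambda_i$ gives
$$(1+\theta_i)\|z_i\|_R^2 + p_i\ell_i(z_i)
\geq \gamma_i - 8\sqrt{2}\|T_i\|_{1,R}\Lambda_i,$$
which implies (\ref{local}).
\end{proof}

Next we choose the weight. It should be close to $y(1-y)\alpha$ for small
$\alpha$, since this is what produces the optimal constant, and it should be
large once $\alpha$ is no longer small. Fix $K = 10^9$. For $0 \leq y \leq 1$
and $0 < \alpha \leq 1/K$ define
$$v(y) = y(1-y), \qquad h(\alpha) = \alpha + K^2\alpha^2\log(1/\alpha),$$
$$r(y,\alpha) = v(y)h(\alpha)\left(1 - \frac{K\alpha}{20}\sqrt{v(y)}\right).$$
Set $h(0) = 0$, and set $r(y,\alpha) = r(y,1/K)$ for $\alpha > 1/K$.
Subscripts on $r$ denote partial derivatives.

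\begin{lemma}\label{lem3}
Let $0 < y < 1$ and $0 < \alpha < 1/K$. Then $r_\alpha$ and
$\Gamma = -\frac{1}{2}r_{yy}$ are positive, and there exists
$\theta \in [0,1]$ such that $\alpha r_{\alpha\alpha} \leq 2\theta r_\alpha$
and
\begin{equation}\label{scalar}
\Gamma > (1+\theta)\alpha(1 + |r_y|) + 4\alpha^2|r_{y\alpha}|
+ 12\alpha\sqrt{2r_\alpha}\left(\Gamma
+ \frac{\alpha r_{y\alpha}^2}{r_\alpha}\right).
\end{equation}
\end{lemma}

\begin{proof}
Put $\beta = K^2\alpha$, $f = \beta\log(1/\alpha)$, and $\mu = K\alpha/20$.
Then $3\beta \leq f \leq K\log K$ and $10\mu < \min(1,\beta)$. We have
$$h = \alpha(1+f), \qquad h' = 1 + 2f - \beta, \qquad
\alpha h'' = 2f - 3\beta,$$
so that $h \leq \alpha h' \leq 2h$ and $0 \leq \alpha h'' \leq h'$. Also
$0 \leq (\mu h)' \leq 2\mu h'$ and $(\mu h)'' \geq 0$. Now differentiate
$r = vh - v^{3/2}\mu h$, using $v \leq \frac{1}{4}$, $v'^2 = 1 - 4v$, and
$v'' = -2$. This gives
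$$|r_y| \leq h, \qquad |r_{y\alpha}| \leq h', \qquad
(1-\mu)vh' \leq r_\alpha \leq vh', \qquad r_{\alpha\alpha} \leq vh'',$$
and
$$\Gamma = h\left(1 + \frac{3\mu}{8\sqrt{v}} - 3\mu\sqrt{v}\right)
\geq h\left(1 - \frac{3\mu}{2}\right) + \frac{3\mu h}{8\sqrt{v}}.$$
Let $\theta_0 = \alpha h''/(2h') \in [0,\frac{1}{2}]$ and
$\theta = \theta_0 + \mu$. Since $\theta_0/(1-\mu) \leq \theta$, we have
$\alpha r_{\alpha\alpha} \leq 2\theta r_\alpha$.

The estimates above show that
$$\alpha\sqrt{2r_\alpha} \leq 2\sqrt{v\alpha h}, \qquad
\Gamma + \frac{\alpha r_{y\alpha}^2}{r_\alpha} \leq \frac{5h}{2v}, \qquad
2\alpha|r_y| + 4\alpha^2|r_{y\alpha}| \leq 10\alpha h
\leq 5h\sqrt{\frac{\alpha h}{v}}.$$
So the right side of (\ref{scalar}) is at most
$(1+\theta)\alpha + 65h\sqrt{\alpha h/v}$. By the choice of $K$,
$$65\sqrt{\alpha h} \leq 65\alpha\sqrt{1 + K\log K}
\leq \frac{3K\alpha}{160} = \frac{3\mu}{8}.$$
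It is therefore enough to prove
$(1+f)(1 - \frac{3}{2}\mu) > 1 + \theta_0 + \mu$. This follows from
$$f - \theta_0 = \frac{2f^2 - \beta f + \frac{3}{2}\beta}{h'}
\geq \frac{f^2 + \beta}{2(1+f)} > \frac{10\mu(f^2 + 1)}{2(1+f)}
\geq \frac{5}{2}\mu(1+f). \qedhere$$
\end{proof}

Combining the lemmas gives a rounding theorem in the semidefinite order.
We will need this form again in Section 2.

\begin{prop}\label{order}
Let $A_1, \ldots, A_m \in M_d(\Cb)$ be positive semidefinite, let
$t \in [0,1]^m$, and let $g > 0$ satisfy $g\tr A_i \leq 1/K$ for all $i$.
Then there exists $s \in \{0,1\}^m$ such that, for both choices of sign,
$$\pm\sum_{i=1}^m (s_i - t_i)A_i \leq \frac{1}{g}I
+ \sum_{i=1}^m v(t_i)h(g\tr A_i)A_i.$$
\end{prop}

\begin{proof}
We may assume that no $A_i$ is zero. Put $H_i = A_i \oplus (-A_i)$,
$B_i = A_i \oplus A_i$, and $W_0 = \sum r(t_i, g\tr A_i)B_i$. Fix
$\delta > 0$. For $x \in [0,1]^m$ and positive definite $G \in \Hc$ let
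$\alpha_i = \frac{1}{2}\tr B_iG$ and
$$F(x,G) = \lambda_{\max}\left(G^{-1} - W_0 + \sum_{i=1}^m
\big((x_i - t_i)H_i + r(x_i,\alpha_i)B_i\big)\right) + \delta\tr G.$$
This function is continuous. As $r \geq 0$, it tends to infinity, uniformly
in $x$, when $\|G\| + \|G^{-1}\| \to \infty$. So it attains its minimum,
which is at most $F(t, gI) = 1/g + 2dg\delta$. Choose a minimizer $(x,G)$
for which $J = \{i: 0 < x_i < 1\}$ is as small as possible.

If $J$ is empty then $x \in \{0,1\}^m$ and
$\sum (x_i - t_i)H_i \leq (1/g + 2dg\delta)I + W_0$. Since $r \leq vh$ and
the cube has finitely many vertices, the proposition then follows by letting
$\delta \to 0$. So suppose that $J$ is not empty.

We first observe that $\alpha_i < 1/K$ for all $i \in J$. Otherwise
$r(x_i,\alpha_i) \geq 2v(x_i) \geq \min(x_i, 1-x_i)$, because
$h(1/K) \geq \log K$. As $\pm H_i \leq B_i$, moving $x_i$ to the nearer
endpoint, where $r$ vanishes, would not increase $F$ and would make $J$
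smaller.

Thus Lemma \ref{lem1} applies to the coordinates in $J$, with
$N_i(y,G) = r(y, \frac{1}{2}\tr B_iG)B_i$. Fix $i \in J$ and drop the index,
evaluating $r$ and its derivatives at $(x_i,\alpha_i)$. Let
$b = G^{1/2}BG^{1/2}$, so that $\tr b = 2\alpha$, and write $b = b^+ + b^-$
with $b^+$ in the first block and $b^-$ in the second. Then
$$T_i(X) = \tfrac{1}{2}r_\alpha(\tr bX)b \qquad\mbox{and}\qquad
z = (1 + r_y)b^+ - (1 - r_y)b^-.$$
The map $T_i$ is positive and symmetric. Let $R$ be the matrix given by
Lemma \ref{lem1} and put $\rho = \tr Rb > 0$. In the notation of Lemma
\ref{lem2}, $\tau = r_\alpha\rho\alpha$ and
$\ell(X) = \frac{1}{2}r_\alpha\rho\tr bX$. With $\Gamma$ and $\theta$ as in
Lemma \ref{lem3},
\begin{align*}
\tr R\,\omega(\xi,X) &= \rho\left(\tfrac{1}{2}r_{yy}\xi^2
+ \tfrac{1}{2}r_{y\alpha}\xi\tr bX
+ \tfrac{1}{8}r_{\alpha\alpha}(\tr bX)^2\right)\\
&\leq -\rho\Gamma\xi^2 + \frac{r_{y\alpha}}{r_\alpha}\xi\,\ell(X)
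+ \theta\frac{\ell(X)^2}{\tau}.
\end{align*}
So (\ref{hyp}) holds with $\gamma = \rho\Gamma$ and
$p = r_{y\alpha}/r_\alpha$, and hence (\ref{local}) holds for some
$i \in J$. We estimate its terms.

Part (b) of Lemma \ref{lem1} gives
$\tr Rb^\pm = \frac{1}{2}(1 \mp r_y)\rho$, and in particular $|r_y| < 1$.
Since $b^+b^- = 0$ and $(b^\pm)^2 \leq (\tr b^\pm)b^\pm$,
$$\|z\|_R^2 \leq \frac{\rho}{2}(1 - r_y^2)
\big((1 + r_y)\tr b^+ + (1 - r_y)\tr b^-\big) \leq \rho\alpha(1 + |r_y|).$$
Next, $\|z\| \leq 4\alpha$, so
$|p\,\ell(z)| = \frac{1}{2}\rho|r_{y\alpha}\tr bz|
\leq 4\rho\alpha^2|r_{y\alpha}|$. Finally, $T_i(X) = \ell(X)b/\rho$ has rank
one. We have $\ell(X)^2 \leq \tau\tr T_i(R)X^2 \leq \tau\|X\|_R^2$ and
$\|b\|_R^2 \leq 2\alpha\rho$, so $\|T_i\|_{1,R} \leq \alpha\sqrt{2r_\alpha}$.
Substituting these bounds and
$p^2\tau = \rho\alpha r_{y\alpha}^2/r_\alpha$ into (\ref{local}) and dividing
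by $\rho$, we contradict (\ref{scalar}).
\end{proof}

The main theorem follows by choosing $g$.

\begin{theo}\label{main}
There is an absolute constant $C$ with the following property. Let
$A_1, \ldots, A_m \in M_d(\Cb)$ be positive semidefinite with
$\tr A_i \leq \epsilon$, let $t_1, \ldots, t_m \in [0,1]$, and put
$\sigma^2 = \|\sum t_i(1-t_i)(\tr A_i)A_i\|$. Then for some
$S \subseteq \{1, \ldots, m\}$,
$$\left\|\sum_{i \in S} A_i - \sum_{i=1}^m t_iA_i\right\|
\leq 2\sigma + C\epsilon\log\left(2 + \frac{\sigma}{\epsilon}\right).$$
In particular, if $\sum A_i \leq I$ and $\epsilon \leq \frac{1}{2}$ then the
left side is at most $\sqrt{\epsilon} + O(\epsilon\log(1/\epsilon))$.
\end{theo}

\begin{proof}
Apply Proposition \ref{order} with $g = 1/(\sigma + K\epsilon)$. The function
$\alpha\log(1/\alpha)$ increases on $(0,1/K]$, so
$$h(g\tr A_i) \leq g(\tr A_i)\big(1 + K^2g\epsilon\log(K + \sigma/\epsilon)\big).$$
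Since $g\sigma \leq 1$, the norm in question is at most
$$\frac{1}{g} + g\sigma^2 + K^2g^2\sigma^2\epsilon\log(K + \sigma/\epsilon)
\leq 2\sigma + K\epsilon + K^2\epsilon\log(K + \sigma/\epsilon).$$
For the last assertion, $\sum A_i \leq I$ implies
$\sigma^2 \leq \epsilon/4$.
\end{proof}

Taking $A_i = u_iu_i^*$ gives the upper bound on $\Delta(\epsilon)$. In that
case $(\tr A_i)A_i = A_i^2$, so $\sigma$ is the matrix standard deviation
that appears in the bounds $4\sigma$ of \cite{KLS} and $3\sigma$ of
\cite{XXZ}.

\section{Hermitian matrices and graphs}

In higher rank $(\tr A_i)A_i$ can be larger than $A_i^2$. When the rank is
bounded we can recover the true standard deviation in the leading term, and
drop positivity, in exchange for a larger error term. The idea is to set
aside the coordinates that become heavy and round them afterwards with
Proposition \ref{order}.

\begin{theo}\label{herm}
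Let $A_1, \ldots, A_m \in M_d(\Cb)$ be Hermitian matrices of rank at most $q$
with $\tr|A_i| \leq \epsilon$, let $t_1, \ldots, t_m \in [0,1]$, and put
$$\sigma_0^2 = \left\|\sum t_i(1-t_i)A_i^2\right\|, \qquad
\sigma^2 = \left\|\sum t_i(1-t_i)(\tr|A_i|)|A_i|\right\|.$$
Then for each $0 < \eta \leq 1$ there exists $S \subseteq \{1, \ldots, m\}$
such that
$$\left\|\sum_{i \in S} A_i - \sum_{i=1}^m t_iA_i\right\|
\leq 2\sqrt{\sigma_0^2 + 5\eta\sigma^2} + \frac{Cq\epsilon}{\eta^2},$$
where $C$ is an absolute constant.
\end{theo}

\begin{proof}
Assume that no $A_i$ is zero. Put $H_i = A_i \oplus (-A_i)$,
$B_i = |A_i| \oplus |A_i|$, $\kappa = \eta^2/(2000q)$, and
$w = v + \eta(v - \frac{2}{3}v^{3/2})$. On $(0,1)$ we have
$-\frac{1}{2}w'' = 1 + \eta(1 + \frac{1}{4\sqrt{v}} - 2\sqrt{v})$, and
$$v \leq w \leq (1+\eta)v, \qquad |w'| \leq 2, \qquad
1 + \frac{\eta}{4\sqrt{v}} \leq -\frac{1}{2}w'' \leq \frac{1}{v}.$$
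Given $J \subseteq \{1, \ldots, m\}$, define
$$N_i(y,G) = \begin{cases}
w(y)\big(H_iGH_i + \eta(\tr B_iG)B_i\big) & i \in J\cr
\kappa v(y)B_i & i \notin J.
\end{cases}$$
Fix $\delta > 0$ and minimize
$$\lambda_{\max}\left(G^{-1} + \sum_{i=1}^m \big((x_i - t_i)H_i
+ N_i(x_i,G)\big)\right) + \delta\tr G$$
over $J$, $x \in [0,1]^m$, and positive definite $G \in \Hc$. As before, the
minimum is attained. Trying $J = \{1, \ldots, m\}$, $x = t$, and $G = gI$,
and using $\sigma_0 \leq \sigma$, we see that it is at most
$$\lambda = \inf_{g > 0}\left(\frac{1}{g}
+ g(\sigma_0^2 + 5\eta\sigma^2 + 2d\delta)\right)
= 2\sqrt{\sigma_0^2 + 5\eta\sigma^2 + 2d\delta}.$$
Choose a minimizer with $J$ as small as possible. Every $i \in J$ then has
$0 < x_i < 1$ and $\alpha_i = \tr B_iG < \kappa/\eta = \eta/(2000q)$, since
otherwise removing $i$ from $J$ would not increase $N_i(x_i,G)$.

We claim that $J$ is empty. If not, apply Lemma \ref{lem1} to the
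coordinates in $J$. Fix $i \in J$, drop the index, and put
$a = G^{1/2}HG^{1/2}$, $b = G^{1/2}BG^{1/2}$, and
$\phi(X) = aXa + \eta(\tr bX)b$. Then $T_i = w\phi$ is positive and
symmetric, and $z = a + w'\phi(I)$. With $R$ as in Lemma \ref{lem1} and
$\nu = \tr R\phi(I)$, condition (c) is exactly (\ref{hyp}) with
$$\theta = 0, \qquad p = w'/w, \qquad \tau = w\nu, \qquad
\gamma = -\tfrac{1}{2}w''\nu.$$
We have $\tr|a| \leq \tr b = \alpha$ and $0 \leq \phi(I) \leq 2\alpha^2I$.
Hence $\|a\|_R^2 \leq \nu$ and $\|\phi(I)\|_R^2 \leq 2\alpha^2\nu$, and
$\|z\| \leq 2\alpha$. It follows that
$$\|z\|_R^2 \leq (1 + 3\alpha)^2\nu, \qquad
|p\,\ell(z)| \leq 4\alpha\nu, \qquad \gamma + p^2\tau \leq 5\nu/v.$$

To bound $\|T_i\|_{1,R}$, use $T_i(R) \leq R$. This implies $waRa \leq R$,
so the matrix $\tilde{a} = R^{1/2}aR^{-1/2}$ has norm at most $w^{-1/2}$.
Its rank is at most $2q$. The map $X \mapsto R^{1/2}X$ embeds
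$(\Hc, \|\cdot\|_R)$ isometrically in $M_{2d}(\Cb)$ with the Hilbert-Schmidt
norm, and it turns $X \mapsto aXa$ into a restriction of
$Y \mapsto \tilde{a}Ya$. As a real linear operator, the latter has trace
norm $2(\tr|\tilde{a}|)(\tr|a|) \leq 4qw^{-1/2}\alpha$. We also have
$w\eta\rho b \leq R$, where $\rho = \tr Rb$. So
$(\tr bX)^2 \leq \alpha\|X\|_R^2/(w\eta\rho)$, while
$\|b\|_R^2 \leq \alpha\rho$. Thus the rank one map
$X \mapsto w\eta(\tr bX)b$ has trace norm at most $\sqrt{w\eta}\,\alpha$.
Altogether
$$\|T_i\|_{1,R} \leq (4q+1)\sqrt{w}\,\alpha \leq 8q\sqrt{v}\,\alpha.$$
By Lemma \ref{lem2}, some $i \in J$ satisfies
$$1 + \frac{\eta}{4\sqrt{v}} \leq (1 + 3\alpha)^2 + 4\alpha
+ \frac{480q\alpha}{\sqrt{v}} \leq 1 + \frac{500q\alpha}{\sqrt{v}}.$$
This contradicts $\alpha < \eta/(2000q)$ and proves the claim.

We have now found $x \in [0,1]^m$ with
$$\pm\sum (x_i - t_i)A_i + \kappa\sum v(x_i)|A_i| \leq \lambda I.$$
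Write $A_i = A_i^+ - A_i^-$ for the decomposition into positive and negative
parts. Apply Proposition \ref{order} to the matrices $A_i^+ \oplus A_i^-$,
with $x$ in place of $t$ and $g = \kappa/(K^2\epsilon)$. Since
$h(\alpha) \leq K^2\alpha$, we have $h(g\tr|A_i|) \leq \kappa$. Combining
the inequalities in the two blocks, we obtain $s \in \{0,1\}^m$ with
$$\pm\sum (s_i - x_i)A_i \leq \frac{2K^2\epsilon}{\kappa}I
+ \kappa\sum v(x_i)|A_i|.$$
Add the last two displays and let $\delta \to 0$.
\end{proof}

Bilu and Linial \cite{BL} conjectured that the edges of any $k$-regular graph
can be signed so that the signed adjacency matrix has norm at most
$2\sqrt{k-1}$. This is false as stated \cite{X, Be1}, and the best general
bound we know of is Beiruty's $\sqrt{5(k-1)}$ \cite{Be2}. Theorem
\ref{herm} shows that the conjecture is true asymptotically.

\begin{coro}
Every finite simple graph of maximum degree $k \geq 1$ has a signing whose
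signed adjacency matrix has norm at most $2\sqrt{k} + O(k^{1/3})$.
\end{coro}

\begin{proof}
To each edge $\{a,b\}$ assign the matrix $e_ae_b^* + e_be_a^*$ and the
coefficient $\frac{1}{2}$. Then $q = \epsilon = 2$, $\sigma_0^2 = k/4$, and
$\sigma^2 = k/2$. Apply Theorem \ref{herm} with $\eta = k^{-1/6}$, and give
the edges in $S$ the sign $+1$ and the others the sign $-1$. The signed
adjacency matrix is twice the error matrix.
\end{proof}

\section{Infinite dimensions}

Our estimates do not involve $d$ or $m$, so they pass to Hilbert space by the
compactness argument used in \cite{AW}. Infinite sums of positive operators
are taken in the strong operator topology.

\begin{theo}\label{inf}
Let $(A_i)$ be a sequence of positive operators on a separable Hilbert space
with $\sum A_i \leq I$ and $\tr A_i \leq \epsilon \leq \frac{1}{2}$, and let
$t_i \in [0,1]$ for each $i$. Then for some $S \subseteq \Nb$,
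$$\left\|\sum_{i \in S} A_i - \sum_{i=1}^\infty t_iA_i\right\|
\leq \sqrt{\epsilon} + O(\epsilon\log(1/\epsilon)).$$
\end{theo}

\begin{proof}
Let $c$ be the bound in the last assertion of Theorem \ref{main}, and let
$(P_n)$ be finite rank projections increasing to $I$. Apply that theorem to
$P_nA_1P_n, \ldots, P_nA_nP_n$ to get $s^{(n)} \in \{0,1\}^n$, and pass to a
subsequence that converges coordinatewise to some $s \in \{0,1\}^\Nb$. If $u$
is a unit vector in the range of $P_j$, then for $n \geq j$,
$$\left|\sum_{i=1}^n (s_i^{(n)} - t_i)\langle A_iu,u\rangle\right| \leq c.$$
Since $\sum \langle A_iu,u\rangle \leq 1$, dominated convergence gives
$|\sum (s_i - t_i)\langle A_iu,u\rangle| \leq c$. Such vectors are dense in
the unit sphere, so $S = \{i: s_i = 1\}$ has the required property.
\end{proof}

\section{Projection formulation}

If $P$ is a projection in $M_m(\Cb)$ or on $l^2$, the vectors $u_i = Pe_i$
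satisfy $\sum u_iu_i^* = P$, and the numbers $\|u_i\|^2$ are the diagonal
entries of $P$. For a diagonal operator $B$ with entries $t_i$ we have
$PBP = \sum t_iu_iu_i^*$. Applying Theorem \ref{main} or Theorem \ref{inf} to
the indices in the support of a diagonal projection $Q$, we get the following
sharpening of the projection theorem in \cite{AW}.

\begin{theo}\label{proj}
Let $P$ be a projection in $M_m(\Cb)$ or on $l^2$, let $Q$ be a diagonal
projection, and suppose that no diagonal entry of $QPQ$ exceeds
$\epsilon \leq \frac{1}{2}$. For every diagonal $B$ with $0 \leq B \leq Q$
there is a diagonal projection $Q' \leq Q$ satisfying
$$\|PQ'P - PBP\| \leq \sqrt{\epsilon} + O(\epsilon\log(1/\epsilon)).$$
\end{theo}

This is also the natural setting for the lower bound. We include a proof for
completeness; a lower bound with the same leading constant is part of the
result announced in \cite{SY}. We use two known facts about a Haar
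distributed unitary $U \in M_m(\Cb)$.

First, if $f$ is a real function on the unitary group which is $L$-Lipschitz
for the Hilbert-Schmidt norm, then $|f(U) - Ef(U)| \geq s$ has probability at
most $2\exp(-cms^2/L^2)$, where $c > 0$ is an absolute constant \cite{MM}.

Second, let $0 < a < \frac{1}{2}$, let $m$ be even, let $P_0$ and $Q$ be
projections of ranks $\lfloor am \rfloor$ and $m/2$, and let $P = UP_0U^*$.
As $m \to \infty$, the expected spectral distribution of $PQP$ converges
weakly to a measure whose support has largest point
$\frac{1}{2} + \sqrt{a(1-a)}$ \cite{Wa, Co}.

\begin{theo}\label{lower}
Let $0 < \epsilon \leq \frac{1}{2}$ and $0 < b < \sqrt{\epsilon(1-\epsilon)}$.
For some $m$ there is a projection $P \in M_m(\Cb)$, with diagonal entries at
most $\epsilon$, such that $\|PQP - \frac{1}{2}P\| > b$ for every diagonal
projection $Q$. Hence $\Delta(\epsilon) \geq \sqrt{\epsilon(1-\epsilon)}$.
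\end{theo}

\begin{proof}
Choose $0 < a < \epsilon$ with $\sqrt{a(1-a)} > b$, and let $P = UP_0U^*$ as
above. Each diagonal entry of $P$ is a $2$-Lipschitz function of $U$ with
mean at most $a$. So with probability tending to $1$, all of them are at most
$\epsilon$.

Let $\varphi(y) = \max(y - \frac{1}{2} - b, 0)$. For a diagonal projection
$Q$ of rank $m/2$, the function $f_Q(U) = \frac{1}{m}\tr\varphi(PQP)$ is
$4m^{-1/2}$-Lipschitz, by the Hoffman-Wielandt inequality. Its mean does not
depend on $Q$ and tends to a positive limit. So for large $m$ the event
$f_Q(U) = 0$ has probability at most $2\exp(-c'm^2)$, where $c' > 0$ does not
depend on $m$. There are at most $2^m$ choices of $Q$. Thus for large $m$ we
can fix $P$, with diagonal entries at most $\epsilon$, such that
$\|PQP\| > \frac{1}{2} + b$ for every diagonal projection $Q$ of rank $m/2$.

For an arbitrary diagonal projection $Q$, either $Q$ or $I - Q$ dominates a
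diagonal projection of rank $m/2$. Therefore $PQP - \frac{1}{2}P$ has an
eigenvalue greater than $b$ or less than $-b$.
\end{proof}

Together, Theorems \ref{main} and \ref{lower} give
$\Delta(\epsilon) = \sqrt{\epsilon} + O(\epsilon\log(1/\epsilon))$. The
examples in Theorem \ref{lower} are tight frames for the range of $P$, with
all coefficients equal to $\frac{1}{2}$. So the same asymptotic formula holds
for Weaver's problem, and allowing arbitrary coefficients or higher rank
costs nothing to leading order.

\begin{thebibliography}{MSS}

\bibitem[AW]{AW}
C. Akemann and N. Weaver, A Lyapunov-type theorem from Kadison-Singer,
{\it Bull. Lond. Math. Soc.} {\bf 46} (2014), 517--524.

\bibitem[Be1]{Be1}
J. Beiruty, Counterexamples to the Bilu-Linial signing conjecture in every
degree $d \geq 3$ and an improved upper bound, arXiv:2611.37383.

\bibitem[Be2]{Be2}
J. Beiruty, An improved bound for Bilu-Linial graph signings in deterministic
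polynomial time, arXiv:2612.00571.

\bibitem[BL]{BL}
Y. Bilu and N. Linial, Lifts, discrepancy and nearly optimal spectral gap,
{\it Combinatorica} {\bf 26} (2006), 495--519.

\bibitem[Bo]{Bo}
M. Bownik, On Akemann-Weaver conjecture, arXiv:2303.12954.

\bibitem[Co]{Co}
B. Collins, Product of random projections, Jacobi ensembles and universality
problems arising from free probability, {\it Probab. Theory Related Fields}
{\bf 133} (2005), 315--344.

\bibitem[EJ]{EJ}
E. Ezeunala and H. Jiang, Kadison-Singer in deterministic polynomial time,
arXiv:2609.17266.

\bibitem[JSS]{JSS}
A. Jadbabaie, A. Saberi, and S. Sra, Kadison-Singer partitions and
Bilu-Linial graph signings in polynomial time, arXiv:2609.23855.

\bibitem[Ka]{Ka}
T. Kathuria, A walk from free probability to matrix discrepancy II: Weaver's
problem and the Kadison-Singer conjecture, arXiv:2609.18913.

\bibitem[KLS]{KLS}
R. Kyng, K. Luh, and Z. Song, Four deviations suffice for rank 1 matrices,
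{\it Adv. Math.} {\bf 375} (2020), 107366.

\bibitem[L]{L}
F. Lehner, Computing norms of free operators with matrix coefficients,
{\it Amer. J. Math.} {\bf 121} (1999), 453--486.

\bibitem[MSS]{MSS}
A. Marcus, D. Spielman, and N. Srivastava, Interlacing families II: mixed
characteristic polynomials and the Kadison-Singer problem, {\it Ann. of
Math.} {\bf 182} (2015), 327--350.

\bibitem[MM]{MM}
E. Meckes and M. Meckes, Spectral measures of powers of random matrices,
{\it Electron. Commun. Probab.} {\bf 18} (2013), no. 78.

\bibitem[SY]{SY}
Song and Yue, work announced in 2026, as reported in \cite{V}, \cite{EJ}, and
\cite{JSS}.

\bibitem[V]{V}
D. Vagnozzi, Hardness of algorithmic Kadison-Singer problem from approximate
hypergraph colouring, arXiv:2611.27740.

\bibitem[Wa]{Wa}
K. Wachter, The limiting empirical measure of multiple discriminant ratios,
{\it Ann. Statist.} {\bf 8} (1980), 937--957.

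\bibitem[XXZ]{XXZ}
J. Xie, Z. Xu, and Z. Zhu, Upper and lower bounds for matrix discrepancy,
{\it J. Fourier Anal. Appl.} {\bf 28} (2022).

\bibitem[X]{X}
Z. Xu, A 3-regular counterexample to the Bilu-Linial signing conjecture,
arXiv:2609.15591.

\end{thebibliography}

\end{document}
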